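\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\h}{\widehat h}
\newcommand{\ee}{\mathbf e}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\KS}{KS}

\title[Small points in large dimension]{Small points on abelian varieties of large dimension over function fields}
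\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a curve of gonality $d$ in characteristic $0$, and let $A/K$ be a polarized abelian variety of dimension $g$ with trivial trace. We prove that the rational points of N\'eron--Tate height at most $h_{\mathrm{Fal}}(A)/(g^2(Cd)^4)$ lie in at most $(Cd)^{8g}$ translates of a proper abelian subvariety, where $C$ is an absolute constant. This gives the Lang--Silverman inequality with constant $(Cd)^{-8g-4}$. For simple $A$, it gives that inequality with a constant polynomial in both $g$ and $d$ outside a subgroup of rank less than $g$.
\end{abstract}

\maketitle

\section{Introduction}

The theorems of Mazur \cite{Maz77} and Merel \cite{Mer96} bound the rational torsion of an elliptic curve over a number field. A conjecture of Lang, extended to abelian varieties by Silverman, asks for a uniform lower bound on the heights of the other points.

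Let $K=k(B)$ be the function field of a smooth projective geometrically integral curve over a field $k$ of characteristic $0$. Write $b$ for the genus of $B$ and $d$ for its gonality. For elliptic curves over $K$, Hindry and Silverman \cite{HS88} proved Lang's conjecture, and Abramovich \cite{Abr96} bounded the torsion in terms of $d$. Bakker and Tsimerman \cite{BT18} treated torsion in the presence of real multiplication. Looper and Yap \cite{LY26} then settled both problems for all abelian varieties with trivial $K/k$-trace, with inexplicit constants depending on $d$ and on the dimension $g$.

Gao and Gu \cite{GG26} gave an explicit proof. Their Lang--Silverman constant is $c(g)d^{-1}(b+1)^{-4g-2}$, with $-\log c(g)$ of order $g^3$. Their bounds in terms of $g$ and $d$ alone are iterated exponentials. Building on their work, Huang \cite{Hua26} bounded the order of the torsion subgroup by $c'(g)(b+1)^{16g}$.

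Our main result describes all points whose height is below a threshold polynomial in $g$ and $d$. In the three statements below, $A/K$ has dimension $g\ge1$ and trivial trace, $L$ is a symmetric ample line bundle, and $h(A)$ is the stable Faltings height. Heights are relative to $K$. Put
\[
\mu(L)=\min_{Z\ne0}h^0(Z,L)^{1/\dim Z}\ge1,\qquad h(A,L)=\max\{\mu(L)h(A),1\},
\]
where $Z$ runs over the abelian subvarieties of $A_{\overline K}$. The letter $C$ denotes an \emph{absolute} constant.

\begin{theorem}\label{main}
There is an abelian subvariety $Z\subsetneq A$, defined over $K$, such that
\[
\Big\{P\in A(K):\ \h_L(P)\le \frac{h(A,L)}{g^2(Cd)^4}\Big\}
\]
is contained in at most $(Cd)^{8g}$ translates of $Z$. In particular, if $A$ is simple over $K$, this set has at most $(Cd)^{8g}$ elements.
\end{theorem}

Exponential growth in $g$ is unavoidable. Indeed, the Jacobian of the curve $y^2=(x-t)\prod_{i=1}^{2g}(x-i)$ is simple over $\C(t)$ and has $4^g$ rational points of order dividing $2$.

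Our second result is of Lang--Silverman type.

\begin{theorem}\label{LS}
The subvariety $Z$ in Theorem \ref{main} can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] If $P\in A(K)$ is not torsion in $A/Z$, for example if $\Z P$ is Zariski dense, then $\h_L(P)\ge (Cd)^{-8g-4}h(A,L)$.
\item[(ii)] The points with $\h_L(P)\le g^{-4}(Cd)^{-12}h(A,L)$ generate a subgroup of rank less than $g$ in $A/Z$.
\end{enumerate}
\end{theorem}

Along the way we bound the points of height zero.

\begin{theorem}\label{torsion}
We have $|A(K)_\tors|\le(Cd)^{4g}$.
\end{theorem}

In all three theorems $d^2$ may be replaced by $b+1$; see Section \ref{sec:end}. We do not determine the best exponents. Powers of the universal elliptic curve over $X(N)$ show that $4g$ in Theorem \ref{torsion} cannot be lowered below $2g/3$. We also do not know whether the constant in Theorem \ref{LS}(i) must be exponential in $g$.

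\subsection{Proof Strategy}
As in \cite{HS88,LY26,GG26}, we compare local contributions with the Faltings height and conclude by an Arakelov inequality. Our global inequality uses jets of auxiliary sections, following Bost's slope method \cite{Bos96} as applied in \cite{GR25,GG26}. That additive places also contribute was observed in \cite{LY26}. Three further ingredients keep the constants absolute.

The first is a multiplicity estimate without the usual factor $g!$. It follows Philippon's scheme \cite{Phi86}, with multiplier ideals in place of B\'ezout's theorem. This use of multiplier ideals is suggested by \cite{EL97} and by Jiang's work on syzygies \cite{Jia20}.

The second is duality, which replaces Zarhin's trick. The periods of $A$ together with the logarithms of the small points form a lattice that behaves as if its covolume were very small. For a local monodromy $\gamma$, the map $\gamma-1$ sends this lattice into the period lattice. This forces a large local contribution, proportional to $\rk(\gamma-1)$, for $A$ or for its dual.

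The third handles the ramification of a map $f:B\to\PP^1$. We work on $B\times_{\PP^1}B$, as in the gonality estimates of \cite{HT12,BT18}, and apply the same duality to the difference of two branches. Wherever the contribution is small, most of the Hodge filtration descends locally to $\PP^1$, and the Arakelov inequality improves accordingly.

\section{Background}

Until Section \ref{sec:end} we take $k=\C$. We identify $\overline K$ with $\C$ abstractly when discussing geometric generic fibers. Constants implied by $\ll$ are absolute, and $\ee(z)=\exp(2\pi iz)$.

\subsection{Polarizations and Covolumes}
A \emph{polarization} on an abelian variety $X$ of dimension $g$ is an ample class $l\in \mathrm{NS}(X)_\Q$. The number $\chi(X)=l^g/g!$ is the covolume of the period lattice for the metric given by $l$; we put $\chi(0)=1$. Abelian subvarieties $Z$, quotients by algebraic subgroups $G$, and the dual $\widehat X$ carry the restricted, quotient and dual metrics. Thus
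\[
\chi(X)=\chi(Z)\chi(X/Z),\quad \chi(X/G)=\frac{\chi(X/G^0)}{[G:G^0]},\quad \chi(\widehat X)=\chi(X)^{-1}.
\]
The characters of the real torus $X/G$ form a subgroup of covolume $\chi(X/G)^{-1}$ in the dual lattice. Submodularity of covolumes (cf.\ \cite{Gra84}) therefore gives
\begin{equation}\label{submod}
\chi(X/G_1)\chi(X/G_2)\le\chi\big(X/(G_1\cap G_2)\big)\,\chi\big(X/(G_1+G_2)\big).
\end{equation}

Let $(X,l)$ be defined over $K$, and let $\Sigma\subset X(K)$ be a finite set containing $0$. Write $\Sigma_Q$ for its image in a quotient $Q$, and $\Sigma(j)$ for the set of sums of $j$ of its elements. Put $\h_l(\Sigma)=\max_{P\in\Sigma}\h_l(P)$.

\begin{definition}
The pair $(X,\Sigma)$ is \emph{$\theta$-bounded} if $\chi(Q)\le\theta^{\dim Q}|\Sigma_Q|$ for every quotient $Q$ of $X_{\overline K}$ by an abelian subvariety.
\end{definition}

For example, $(\widehat X,\{0\})$ is $\theta$-bounded exactly when $\chi(Z)\ge\theta^{-\dim Z}$ for all $Z\subseteq X_{\overline K}$.

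\begin{lemma}\label{HN}
For $\theta>0$ there is an abelian subvariety $R\subseteq X$, defined over $K$, such that:
\begin{enumerate}
\item[(i)] $(R,(\Sigma-\Sigma)\cap R)$ is $\theta$-bounded;
\item[(ii)] $|\Sigma_{X/R}|\le\chi(X/R)\theta^{-\dim X/R}$;
\item[(iii)] if $\Sigma$ is a group and $Y=X/(R+\Sigma)$, then $(\widehat Y,\{0\})$ is $\theta^{-1}$-bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
For algebraic subgroups $G\subseteq X_{\overline K}$ put
\[
\Phi(G)=\chi(X/G)\,\theta^{-\dim X/G}/|\Sigma_{X/G}|.
\]
A lattice has finitely many subgroups of bounded covolume, so $\Phi$ has a maximum. Since $\Phi(G)\le\Phi(G^0)$, we may choose a connected maximizer $R$ of largest dimension.

Let $R'$ be a Galois conjugate of $R$. As $\Sigma$ is rational, it has equally many classes modulo $R$, $R'$ and $R\cap R'$. By \eqref{submod}, $\Phi(R\cap R')\Phi(R+R')\ge\Phi(R)^2$. So $R+R'$ is a maximizer, and $R'=R$.

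Put $\Sigma'=(\Sigma-\Sigma)\cap R$. For $Z\subseteq R$ we have $|\Sigma_{X/Z}|\le|\Sigma_{X/R}|\,|\Sigma'_{R/Z}|$, so $\Phi(Z)\le\Phi(R)$ gives (i). Part (ii) says $\Phi(R)\ge\Phi(X)$. In (iii) we have $\Phi(R+\Sigma)=\Phi(R)$, and it suffices to compare with the preimages of the abelian subvarieties of $Y$.
\end{proof}

Call $l$ \emph{normalized} if $\chi(X)\le2^{\dim X}$ and $\chi(Z)\ge1$ for all $Z\subseteq X_{\overline K}$. Then every quotient has $\chi\le2^{\dim X}$.

If the graded pieces of a filtration $(X_i)$ of $X$ are normalized, so is $X$. Indeed, the map $(Z\cap X_i)^0/(Z\cap X_{i-1})^0\to X_i/X_{i-1}$ has finite kernel and does not increase distances.

\begin{lemma}\label{normalize}
There is a normalized polarization $l$ on $A$, defined over $K$, with $\h_l\le2\h_L/\mu(L)$.
\end{lemma}

\begin{proof}
Apply the construction in Lemma \ref{HN} with $\Sigma=\{0\}$ and $\theta=\mu_1=\mu(L)$. It gives $A_1\ne0$ over $K$ with $\chi(A_1)=\mu_1^{\dim A_1}$. Repeating in $A/A_1$ gives a filtration $(A_i)$ and numbers $\mu_1\le\mu_2\le\cdots$. Here $\mu_i$ is the minimum of $\chi(Z)^{1/\dim Z}$ over $0\neq Z\subseteq A_i/A_{i-1}$, and it is attained by $A_i/A_{i-1}$ itself. Multiply the metric on $A_i\cap A_{i-1}^\perp$ by a rational number in $[1/\mu_i,2/\mu_i]$. The resulting $l$ is normalized, and $2L/\mu_1-l$ is nef.
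\end{proof}

\subsection{Heights}
Degrees on a finite cover of $B$ are divided by the degree of the cover. On a cover where $X$ is semistable, the Hodge bundle $E$ is nef of degree $h(X)$, and the kernel of the Kodaira--Spencer map has degree at most $0$ \cite{Zuo00}. The height $h$ is additive and invariant under isogeny, and it vanishes only for isotrivial varieties.

For sufficiently divisible $n$, a symmetric rigidified line bundle of class $nl$ has a cubical extension to the N\'eron model on such a cover. This extension induces the canonical metrics, and its pullback by a point $P$ has degree $n\h_l(P)$ \cite{MB85}.

\subsection{Periods Near a Place}\label{sec:periods}
We use the standard theory of degenerating abelian varieties \cite[Chapters II--III]{FC90}. Let $u$ be a parameter at $x\in B$, and write $u=\ee(s)$. Let $\cO$ be the valuation ring of convergent Puiseux series, with $\ord u=1$ and maximal ideal $\mathfrak m$. Let $\sigma$ be its automorphism $s\mapsto s+1$. Let $\cL$ be the Lie algebra of the semiabelian model of $X$ over $\cO$.

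For a finitely generated $\Gamma\subset X(K)$, let $\Lambda_\Gamma$ be the group of logarithms $\lambda(s)$ of points of $\Gamma$, defined for $\operatorname{Im}s\gg0$. It contains the period lattice $\Lambda$. Put $V=\Lambda_\Q$ and $V_\Gamma=(\Lambda_\Gamma)_\Q$, and view $l$ as a symplectic form on $V$. The monodromy $(\gamma\lambda)(s)=\lambda(s+1)$ satisfies
\begin{equation}\label{integral}
(\gamma-1)\Lambda_\Gamma\subseteq\Lambda.
\end{equation}
Write $\gamma=\gamma_0(1+N)$ for its Jordan decomposition, so that $\gamma_0$ has finite order. A multiple of any point has a logarithm in $\cL$. Hence $N^2=0$ and $NV_\Gamma=NV$.

Choose a rational Lagrangian between $NV$ and $V\cap\ker N$. It generates $\cL$, and in suitable rational symplectic coordinates
\begin{equation}\label{coords}
V=\tau\Q^g+\Q^g,\qquad\cL=\cO^g,\qquad\tau=s\beta+\tau^\circ.
\end{equation}
Here $\beta$ is rational and positive semidefinite, $\tau^\circ\in M_g(\cO)$, and $N(\tau a+a')=\beta a$.

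The rule $\phi(\lambda)=\lambda-sN\lambda$ defines a surjection $\phi:V_\Gamma\otimes\cO\to\cL$, with $\sigma\phi=\phi(\gamma_0\otimes\sigma)$. Let $F_\Gamma\subseteq V_{\Gamma,\C}$ be the kernel of its reduction modulo $\mathfrak m$, and put $F=F_\Gamma\cap V_\C$. For $\operatorname{Im}s\gg0$, the subspace $(1-sN)F$ defines a polarized Hodge structure of weight $-1$ on $V$. We call it the \emph{orbit structure}.

Let $\varpi_u$ be the projector onto the generalized $1$-eigenspace of $\gamma$, and put $V^u=\varpi_uV$. Define
\[
2\nu=\dim V/V^u,\qquad t=\dim NV^u,\qquad c_x=\rk(\gamma-1|V)=2\nu+t.
\]
Thus $c_x=0$ exactly when $X$ has good reduction at $x$. On $V'=(1-\varpi_u)V$ we have $1\le|\det(\gamma-1)|\le4^\nu$. Moreover $\varpi_u\Lambda/(\Lambda\cap V^u)\cong(1-\varpi_u)\Lambda/(\Lambda\cap V')$, and $(\gamma-1)^2$ maps $(1-\varpi_u)\Lambda$ into $\Lambda\cap V'$. Hence
\begin{equation}\label{index}
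[\varpi_u\Lambda:\Lambda\cap V^u]\le16^\nu .
\end{equation}

\section{A Multiplicity Estimate}

\begin{theorem}\label{mult}
Let $(X,l)$ be a polarized complex abelian variety of dimension $g$. Let $\Sigma\ni0$ be a finite subset, and let $D\equiv l$ be an effective $\Q$-divisor. Let $w$ be a divisorial valuation centered at $0$, with log discrepancy $a(w)$. Suppose that $w(t_P^*D)\ge a(w)$ for all $P\in\Sigma(g)$, where $t_P$ is translation by $P$. Then there is an abelian subvariety $Z\neq X$ such that $Q=X/Z$ satisfies $|\Sigma_Q|<8^{\dim Q}\chi(Q)$.
\end{theorem}

Besides Nadel vanishing \cite{Laz04}, we use two known results.
\begin{enumerate}
\item[(A)] Let $\Delta\ge0$ be a $\Q$-divisor on $X$, and let $Y$ be a log canonical center, the pair being log canonical at the generic point of $Y$. On the normalization $Y'$ of $Y$, the class $\Delta|_{Y'}-K_{Y'}$ is the sum of an effective divisor and the birational pushforward of a nef divisor \cite[Theorem 1.2]{FH23}.
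\item[(B)] A resolution $\widetilde Y$ of a subvariety of dimension $m\geq 1$ with trivial stabilizer in an abelian variety has $\vol(K_{\widetilde Y})\ge m!$. Indeed, it is of general type \cite[Theorem 10.9]{Uen75}, so its canonical bundle has positive Euler characteristic \cite[Theorem 3]{EL97}. By the Severi inequality \cite{Bar15,Zha14}, the volume is at least $2\,m!$ times that Euler characteristic.
\end{enumerate}

\begin{proof}
\emph{Step 1: a component with many translates.} Choose $n$ with $nD$ integral. For $0\le j\le g$, let $\mathfrak a_j$ be the sum of the ideals of the divisors $t_P^*(nD)$ with $P\in\Sigma(j)$. Let $S_j$ be the subscheme defined by the multiplier ideal $\mathcal J(\mathfrak a_j^{1/n})$.

This is also the multiplier ideal of an effective $\Q$-divisor $\Delta_j\equiv2l$. To see this, let $p$ be a log resolution, on which $\mathfrak a_j$ becomes $\cO(-G_j)$. The divisors $p^*t_P^*(nD)-G_j$ are effective, numerically equivalent, and have no common point. So they are nef, and $2p^*D-G_j/n$ is nef and big. Write this class as a small effective divisor plus a general ample $\Q$-divisor, add $G_j/n$, and push forward.

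As sets, $S_{j+1}+\Sigma\subseteq S_j$. Also $0\in S_g$ and $\dim S_0<g$. So $\dim S_j=\dim S_{j+1}=m$ for some $j<g$. Let $Y$ be an $m$-dimensional component of $S_{j+1}$. Then $Y+P$ is a component of $S_j$ for every $P\in\Sigma$.

\emph{Step 2: an upper bound.} We claim that for every ample rational class $H$,
\begin{equation}\label{upper}
H^m\cdot[S_j]/m!\le(3l+H)^g/g! .
\end{equation}
Write $H=H_0/a$ with $H_0$ very ample. For divisible $i$, let $S=[i]^{-1}S_j$, and let $J$ be a line bundle of class $3i^2l$. Apply Nadel vanishing to $[i]^*\Delta_j$. For $y\ge0$ it shows that $J\otimes H_0^y|_S$ has no higher cohomology, and that its Euler characteristic $\psi(y)$ is at most $h^0(X,J\otimes H_0^y)$.

The $r$th forward difference of $\psi$ at $0$ is the Euler characteristic of $J\otimes H_0^r$ on the intersection of $S$ with $r$ general members of $|H_0|$. By the Koszul resolution this sheaf has no higher cohomology. So all these differences are nonnegative, and
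\[
\psi(y)\ge\binom ym H_0^m\cdot[S]=\binom ym i^{2g-2m}H_0^m\cdot[S_j].
\]
Take $y=i^2/a$, divide by $i^{2g}$, and let $i\to\infty$. This proves \eqref{upper}.

Let $G$ be the stabilizer of $Y$, let $Z=G^0$, and let $q:X\to Q=X/Z$ be the quotient. Put $z=\dim Z$, $\overline Y=q(Y)$ and $\bar m=m-z<\dim Q$. Write $l=l_1+q^*l_Q$, where $l_1$ is nef, $l_1^{z+1}=0$ and $l_1|_Z=l|_Z$. Apply \eqref{upper} to $H=yl_1+q^*l_Q$, divide by $y^z\chi(Z)$, and let $y\to\infty$. We obtain
\begin{equation}\label{upper2}
\frac{|\Sigma_Q|}{[G:Z]}\cdot\frac{l_Q^{\bar m}\cdot\overline Y}{\bar m!}\le4^{\dim Q}\chi(Q).
\end{equation}

\emph{Step 3: a lower bound.} If $\bar m=0$, then $G=Z$ and we are done. Otherwise let $\widetilde Y$ be a resolution of $\overline Y$. The map $\overline Y\to Y/G$ is \'etale of degree $[G:Z]$, so (B) gives $\vol(K_{\widetilde Y})\ge[G:Z]\,\bar m!$.

The variety $Y$ is a log canonical center of $c\Delta_{j+1}$ for some $c\le1$. Intersecting (A) with $l_1^z(q^*l_Q)^{\bar m-1}$ gives $K_{\widetilde Y}\cdot l_Q^{\bar m-1}\le2\,l_Q^{\bar m}\cdot\overline Y$. By Fujita approximation and the Khovanskii--Teissier inequality \cite{Laz04}, it follows that $\vol(K_{\widetilde Y})\le2^{\bar m}l_Q^{\bar m}\cdot\overline Y$. Together with \eqref{upper2}, these bounds give $|\Sigma_Q|\le2^{\bar m}4^{\dim Q}\chi(Q)$.
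\end{proof}

\section{Local Estimates for Theta Functions}

We keep the notation of Section \ref{sec:periods}.

\begin{definition}\label{localq}
A \emph{local quotient} of $(X,\Gamma)$ at $x$ is one of the following maps. Each has a \emph{dimension} $r$, required to be positive, and a \emph{slope} $\mu=\chi^{1/r}$.
\begin{enumerate}
\item[(I)] The projector $\varpi=1-\varpi_u$. Here $r=\nu$ and $\chi=\covol(\varpi\Lambda_\Gamma)$.
\item[(II)] A projector $\varpi$ of $V_\Gamma$ onto a subspace of $V^u$ of dimension $2r\ge2\nu$, which commutes with $\gamma$, preserves $F_\Gamma$, and is $l$-orthogonal on $V$. Here $\chi=\covol(\varpi\Lambda_\Gamma)$.
\item[(III)] The map $N\varpi_u$ onto $NV^u$. Here $r=t$ and $\chi=\covol(N\varpi_u\Lambda_\Gamma)^2$.
\end{enumerate}
In (I) and (II) we use the symplectic volume. In (III) we use the Euclidean norm $\|Nv\|^2=|l(v,Nv)|$ for $v\in V^u$.
\end{definition}

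Multiplying $l$ by a constant multiplies every slope by that constant. Below, colengths are measured by $\ord$.

\begin{lemma}\label{weights}
In cases \textup{(I)} and \textup{(II)} there is a lattice $\cD\subseteq\cL$ containing $\phi(\ker\varpi)$ such that $\cL/\cD\cong\bigoplus_{j=1}^r\cO/u^{a_j}$, with $0<a_j\le1$ and $\prod a_j\ge(2\pi)^{-r}$.
\end{lemma}

\begin{proof}
The spaces $F$ and $V_\C/F$ are dual. So the eigenvalues of $\gamma_0$ other than $1$ are $\ee(b_j)$ on $F$ and $\ee(-b_j)$ on $V_\C/F$, for certain $b_1,\dots,b_\nu\in(0,1)$. They satisfy
\[
\prod(2\pi b_j)\ge\prod|1-\ee(b_j)|=|\det(\gamma-1|V')|^{1/2}\ge1 .
\]

In case (I), choose a basis of $\cL$ consisting of eigenvectors of $\sigma$. Let $\cD$ be spanned by its invariant members and by $u^{b_j}$ times the others. Then $\cD$ contains all $\sigma$-invariant vectors of $\cL$, and hence contains $\phi(\ker\varpi)$.

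In case (II), let $\cD=\phi(\ker\varpi\otimes\cO)+u\cL$, and put $V_2=\varpi V_\Gamma$. Then $\cL/\cD$ is the quotient of $V_2\otimes\cO/u$ by $\varpi(\ker\phi)$. Choose a basis of $\ker\phi$ consisting of eigenvectors of $\gamma_0\otimes\sigma$. Since $\gamma_0$ is trivial on $V_2$, the image of a vector with eigenvalue $\ee(b)$, $0\le b<1$, is congruent modulo $u$ to $u^bv$ with $v\in V_{2,\C}$. The vectors $v$ with $b=0$ span the $r$-dimensional space $\varpi F_\Gamma$. The other exponents are $b_1,\dots,b_\nu$.

Select a maximal family of the remaining $v$ that is independent modulo $\varpi F_\Gamma$, greedily in order of increasing exponent. This shows that the $a_j$ smaller than $1$ form a subfamily of the $b_j$. As $\nu\le r$, the bound follows.
\end{proof}

Take $n$ sufficiently divisible, and let $L_n$ be the symmetric line bundle of class $nl$ with trivial semicharacter. In the coordinates \eqref{coords}, consider the theta series
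\[
\vartheta_c(z)=\sum_{m\in\Q^g}c(m)\,\ee\big(n(\tfrac12m\tau m+mz)\big),
\]
where $c$ is periodic and supported on a lattice. A vector $\lambda=\tau a+a'\in V$ acts on them by
\[
U_\lambda\vartheta(z)=\ee\big(n(\tfrac12a\tau a+az+\tfrac12aa')\big)\vartheta(z+\lambda).
\]
The induced action on $c$ does not depend on $\tau$. Let $\cS$ be the space of $c$ fixed by $\Lambda$, and let $\cW_x^\vartheta$ be the $\cO$-span of the $\vartheta_c$ with $c\in\cS$.

Classically, $\cW_x^\vartheta$ is a lattice in $H^0(X,L_n)\otimes\operatorname{Frac}\cO$. At a point $z\in s\beta y+\cO^g$ with $y\in\Q^g$, the canonical metric has valuation
\[
v(\vartheta;z)=\ord\vartheta(z)+\tfrac n2\,y\beta y;
\]
see \cite{FC90,DS22}. We have $v(U_\lambda\vartheta;z)=v(\vartheta;z+\lambda)$. Moreover
\begin{equation}\label{tropical}
v(\vartheta_c;z)\ge\min_{c(m)\ne0}\tfrac n2(m+y)\beta(m+y)\ge0 .
\end{equation}

\begin{proposition}\label{local}
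Given a local quotient of dimension $r$ and slope $\mu$, there is a lattice $\cD\subseteq\cL$ of colength at most $r$ with the following property. In suitable coordinates and for all large divisible $n$, the lattice $\cW_x^\vartheta$ has a basis at least half of whose members satisfy
\[
v(\vartheta;\lambda+z)\ge nr\mu/160\qquad\text{for all }\lambda\in\Lambda_\Gamma,\ z\in\cD .
\]
\end{proposition}

\begin{proof}
\emph{Case} (III). Take $\cD=\cL$. The space $\cS$ has a basis of functions supported on single cosets of the lattice $\{a:\tau a+a'\in\Lambda\text{ for some }a'\}$. These cosets run through $\frac1n(\Lambda\cap\Q^g)^\vee$. So their images under $m\mapsto N\varpi_u(\tau m)$ equidistribute in the torus $(NV^u)_{\mathbb R}/N\varpi_u\Lambda_\Gamma$ as $n\to\infty$.

If the image of a coset is at distance $\varrho$ from $0$, then \eqref{tropical} gives $v(\vartheta_c;\lambda+z)\ge n\varrho^2/2$. A ball of radius $\varrho$ has volume at most $(2\pi\exp(1)\varrho^2/r)^{r/2}$. For $\varrho^2=r\mu/80$ this is less than half the volume $\mu^{r/2}$ of the torus.

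\emph{Cases} (I) \emph{and} (II). Take $\cD$ from Lemma \ref{weights}. Put $V_1=V\cap\ker\varpi$ and $V_2=\varpi V$, and choose coordinates adapted to $V_1\oplus V_2$. Then $\beta$ is block diagonal. Since $\phi(V_1)\subset\cD$, we have $\cD=\cO^{g-r}\oplus\cD_2$, and the columns of $\tau_{21}$ lie in $\cD_2$.

Let $\Lambda_1=(1-\varpi)\Lambda$ and $\Lambda_2=\varpi\Lambda_\Gamma$. For divisible $n$, the group $\Lambda_1\oplus\Lambda_2\supseteq\Lambda$ acts on $\cS$. Each eigenspace is a tensor product $\cS_1\otimes\cS_2$ of eigenspaces for $\Lambda_1$ and $\Lambda_2$, with $\dim\cS_2=n^r\chi$. Fix an eigenspace and a member $c_1$ of a basis of $\cS_1$. The corresponding summand of $\cW_x^\vartheta$ consists of the series
\[
\vartheta(z_1,z_2)=\sum_{m}c_1(m)\,\ee\big(n(\tfrac12m\tau_{11}m+mz_1)\big)\,\psi(z_2+\tau_{21}m),
\]
where $\psi\in\cS_2\otimes\cO$ is a theta series for $\tau_{22}$.

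Expand $\psi$ at $0$ in a basis of $\cO^r$ adapted to $\cD_2$. Its coefficients lie in $\cO$. Give the $j$th variable weight $a_j$, and put $T=r\mu/40$. For large $n$, the number of monomials of weight less than $nT$ is at most
\[
\frac{(nT+r)^r}{r!\prod a_j}\le(1+o(1))\Big(\frac{2\pi\exp(1)}{40}\Big)^rn^r\chi<\tfrac12n^r\chi .
\]
So the $\psi$ in which these monomials do not occur form a direct summand of at least half the rank. Such $\psi$ have order at least $nT$ on $\cD_2$.

Now let $\lambda\in\Lambda_\Gamma$, and put $\lambda_1=\lambda-\varpi\lambda$. Since $\vartheta$ is an eigenvector for $\Lambda_2$, we have $v(\vartheta;\lambda+z)=v(\vartheta;\lambda_1+z)$. Also $\lambda_1=sN\lambda_1+\phi(\lambda_1)$, with $N\lambda_1\in NV_1$ and $\phi(\lambda_1)\in\cD$. Thus every argument of $\psi$ lies in $\cD_2$. Completing the square in the first block, as in \eqref{tropical}, gives $v(\vartheta;\lambda+z)\ge nT$.
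\end{proof}

\section{A Global Inequality}

\begin{theorem}\label{global}
Let $(X,\Sigma)$ be $\theta$-bounded, with $\theta$ rational and $\dim X=g$, and let $\Gamma$ be generated by $\Sigma$. At each of finitely many places $x$, choose a local quotient of dimension $r_x$ and slope $\mu_x\ge\kappa\theta$, where $\kappa\ge5120$. Then
\[
\sum_xr_x\le\frac{5120}{\kappa}\big(h(X)+g^2\theta^{-1}\h_l(\Sigma)\big).
\]
\end{theorem}

\begin{proof}
Rescaling $l$, we may assume that $\theta=1/8$. Fix a large divisible $n$ and put $W=H^0(X,L_n)$. We work on a Galois cover of $B$ over which $X$ is semistable and all the local lattices are defined, using conjugate data at conjugate places. At the places not chosen, take $\cD=\cL$. The duals of the lattices $\cD$ form a vector bundle $E'\supseteq E$ of rank $g$. It is nef, and $\deg E'\le h(X)+\sum r_x$.

\emph{The theta bundle.} The lattices $\cW_x^\vartheta$ form a vector bundle $\cW^\vartheta$ of slope $-h(X)/2$. This is the key formula of \cite{MB85}; we recall the reason. The matrix of $L^2$ inner products of a basis $(\vartheta_c)$ is a constant matrix times $(\det\operatorname{Im}\tau)^{-1/2}$. So
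\[
(\textstyle\bigwedge\vartheta_c)^{2}\otimes(dz_1\wedge\dots\wedge dz_g)^{\dim W}
\]
has constant norm. Hence $(\det\cW^\vartheta)^2\otimes(\det E)^{\dim W}$ has a flat metric extending across every place, and so has degree $0$.

Let $\cW$ be the bundle with generic fiber $W$ defined by the conditions
\[
v(\vartheta;P+\exp z)\ge0\qquad(P\in\Sigma(g),\ z\in\mathfrak m\cD).
\]
Equivalently, $t_P^*\vartheta$ has integral Taylor coefficients, in the logarithmic coordinates $E'$ and an integral trivialization of the cubical extension. By \eqref{tropical}, $\cW\supseteq\cW^\vartheta$. By Proposition \ref{local},
\begin{equation}\label{slopelower}
\frac{\deg\cW}{\dim W}\ge-\frac{h(X)}2+\frac n{320}\sum_xr_x\mu_x .
\end{equation}

\emph{An upper bound.} Choose logarithmic coordinates on the generic fiber adapted to the Harder--Narasimhan filtration of $E'$. Fix a rational $\epsilon>0$, and give each coordinate the weight $\epsilon$ plus its slope. This defines a monomial valuation $w$ with $a(w)=\deg E'+g\epsilon$.

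Let $E_j$ be the quotient bundle of $\operatorname{Sym}^jE'$ by the monomials of weight at least $n\,a(w)$. It vanishes for large $j$. Tensor products of semistable bundles are semistable in characteristic $0$, so all Harder--Narasimhan slopes of $E_j$ are at most $n\,a(w)$.

Apply Theorem \ref{mult} to $\frac1n\operatorname{div}\vartheta$ for a nonzero section $\vartheta$. Since $(X,\Sigma)$ is $\frac18$-bounded, there is $P\in\Sigma(g)$ with $w(t_P^*\vartheta)<n\,a(w)$. Filter $\cW$ by the successive vanishing of the Taylor terms in $E_j\otimes P^*L_n$, taking $j$ in increasing order for each $P$. The first nonzero such term does not depend on the trivialization, because units have $w=0$. So each graded piece of $\cW$ injects into some $E_j\otimes P^*L_n$, and
\[
\frac{\deg\cW}{\dim W}\le n\Big(h(X)+\sum_xr_x+g\epsilon+g^2\h_l(\Sigma)\Big).
\]
Compare this with \eqref{slopelower}, and let $n\to\infty$ and $\epsilon\to0$. As $\mu_x/320-1\ge\kappa/5120$, the theorem follows.
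\end{proof}

\section{Monodromy and Ramification}

Fix a map $f:B\to\PP^1$ of degree $d$, with ramification indices $e_x\le e\le d$. Let $\kappa$ be a large absolute integer, chosen below, and put $M=6\kappa^2de$.

Let $l$ be a normalized polarization on $A$. Let $\Sigma\subset A(K)$ be a finite set containing $0$, and let $\Gamma$ be the group it generates. We assume one of the following.
\begin{enumerate}
\item[(a)] $A$ is simple over $K$, and $\Sigma$ is a group of order greater than $(2M)^{2g}$.
\item[(b)] $|\Sigma_{A/Z}|>(2M)^{2g}$ for every abelian subvariety $Z\subsetneq A_{\overline K}$.
\end{enumerate}
In both cases $(A,\Sigma)$ is $M^{-2}$-bounded. This is immediate in (b). In (a), apply Lemma \ref{HN} with $\theta=M^{-2}$; part (ii) excludes $R=0$, so $R=A$. Also $(\widehat A,\{0\})$ is $1$-bounded. Put
\[
\eta=g^2M^2\h_l(\Sigma),\qquad H=h(A)+\eta .
\]
The goal of this section is the following.

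\begin{proposition}\label{core}
There is an integer $S$ with $2h(A)\le S\le H$ and $\sum_xc_x\le S$.
\end{proposition}

\subsection{Places of Bad Reduction}

\begin{lemma}\label{conductor}
We have $\sum_xc_x\ll H/M$.
\end{lemma}

\begin{proof}
Suppose $c_x>0$. We find local quotients of $(A,\Gamma)$ and of $(\widehat A,0)$, of the same dimension $r\ge c_x/3$, whose slopes satisfy $\mu\mu'\ge1/256$. The period lattice of $\widehat A$ is the $l$-dual $\Lambda^*\subset V$ of $\Lambda$.

If $\nu\ge t$, use type (I). The lattice $\varpi\Lambda^*$ is dual to $\Lambda\cap V'$. By \eqref{integral}, $(\gamma-1)^2$ maps $\varpi\Lambda_\Gamma$ into $\Lambda\cap V'$. Hence $\chi\chi'\ge16^{-\nu}$.

If $t>\nu$, use type (III). For $\lambda\in\Lambda_\Gamma$ and $\lambda'\in\Lambda^*\cap V^u$, the inner product of $N\varpi_u\lambda$ with $N\lambda'$ is $\pm l(\lambda',(\gamma-1)\lambda)$, which is an integer. By \eqref{index} for $\Lambda^*$, we get $\chi\chi'\ge256^{-\nu}$.

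Thus at each bad place either $\mu\ge(M/16)M^{-2}$ or $\mu'\ge M/16$. Apply Theorem \ref{global} to $A$ and to $\widehat A$.
\end{proof}

The next lemma produces dual pairs of type (II).

\begin{lemma}\label{pairing}
Let $(X,\Gamma)$ and $Y$ be given near a place, with $X$ and $Y$ polarized. Let $\delta:V_\Gamma\to V_Y^u$ be a $\Q$-linear map commuting with $\gamma$, with $\delta(F_\Gamma)\subseteq F_Y$. Then $\delta(V_\Gamma)=\delta(V)$, and this space has even dimension $2r$.

Suppose that $r\ge\max\{\nu_X,\nu_Y,1\}$, that $\delta|_V$ has norm at most $\sqrt2$ for the orbit structures, and that $[\delta\Lambda_\Gamma:\delta\Lambda_\Gamma\cap\Lambda_Y]\le3^r$. Then $(X,\Gamma)$ and $(\widehat Y,0)$ have local quotients of dimension $r$ with $\mu\mu'\ge1/6$.
\end{lemma}

\begin{proof}
The map $\delta|_V$ is a morphism of orbit structures. Since $V_{\Gamma,\C}=V_\C+(1-sN)F_\Gamma$, the image of $V_\Gamma$ in $V_Y/\delta V$ is a rational subspace of $F^0$ in a Hodge structure of weight $-1$. It is therefore zero.

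Let $V_2$ be the orthogonal complement of $V\cap\ker\delta$ in $V$, and put $\varpi=(\delta|_{V_2})^{-1}\delta$. Let $\varpi'$ be the orthogonal projector onto $\delta V$. Both are of type (II). The lattice $\varpi'\Lambda_Y^*$ is dual to $\Lambda_Y\cap\delta V$, so
\[
1/\chi'=\covol(\Lambda_Y\cap\delta V)\le3^r\covol(\delta\Lambda_\Gamma)\le6^r\chi.\qedhere
\]
\end{proof}

\subsection{The Fiber Product}
Let $B_2$ be the normalization of $B\times_{\PP^1}B$. Its projections $p_1,p_2$ each have total degree $d$. On each component consider $X=p_1^*A\times p_2^*A$, with $\Sigma$ embedded diagonally. The product polarization is normalized.

Let $R\subseteq X$ be given by Lemma \ref{HN} with $\theta=1/M$. Put $\Sigma_R=(\Sigma-\Sigma)\cap R$, so that $(R,\Sigma_R)$ is $M^{-1}$-bounded. In case (a), put $Y=X/(R+\Sigma)$; then $(\widehat Y,\{0\})$ is $M$-bounded. In case (b), Lemma \ref{HN}(ii) gives $|\Sigma_{X/R}|\le(2M)^{2g}$. So $R$ surjects onto $p_1^*A$, and
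\begin{equation}\label{dimR}
\dim R\ge g\qquad\text{in case (b)}.
\end{equation}
Summed over the components, each of $h(R)$, $h(Y)$ and $g^2M\h(\Sigma_R)$ is $\ll dH$.

Fix $x\in B$, and choose $u$ so that $u^{e_x}$ is the pullback of a parameter on $\PP^1$. For $0<j<e_x$, the branch $(u,\ee(j/e_x)u)$ gives a point $x_j\in B_2$ with parameter $u$. These points are distinct.

At $x_j$ we identify $(\lambda,\lambda')$ with the logarithm $(\lambda(s),\lambda'(s+j/e_x))$. The logarithms of the diagonal $\Gamma$ are then the pairs in $\Lambda_\Gamma^2$ with $\lambda-\lambda'\in\Lambda$. The monodromy is $\gamma\oplus\gamma$. The subspace $F_\Gamma$ for the second factor is $\rho^{-1}F_\Gamma$, where $\rho=1+(j/e_x)N$.

Define a map from the logarithms of $(R,\langle\Sigma_R\rangle)$ to $V$ by
\[
\delta(\lambda,\lambda')=\varpi_u(\lambda-\rho\lambda'),
\]
and let $2r(x,j)$ be its rank. In case (a), let $q:V\oplus V\to V_Y$ be the quotient map. Define $\delta':V_\Gamma=V\to V_Y$ by
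\[
\delta'(\lambda)=\varpi_uq(\lambda,\rho^{-1}\lambda),
\]
and let $2r'(x,j)$ be its rank. In case (b), put $r'=r$.

\begin{lemma}\label{ranks}
We have $\sum_{x}\sum_{0<j<e_x}\big(r(x,j)+r'(x,j)\big)\ll H/\kappa$.
\end{lemma}

\begin{proof}
Since $\log(16e)\le3d$, Lemma \ref{conductor} gives
\begin{equation}\label{small}
\sum_xe_xc_x\log(16e_x)\ll H/\kappa .
\end{equation}
So we need only consider the nonzero terms that are at least $c_x\log(16e_x)$.

We check the hypotheses of Lemma \ref{pairing} for these terms. Both maps commute with $\gamma$ and respect the subspaces $F$. Both have norm at most $\sqrt2$, because $\rho$ is an isometry between the orbit structures of the two factors. Also $\nu_R,\nu_Y\le2\nu\le c_x$.

The image of the lattice under $\delta$ lies in $\varpi_u\Lambda+e_x^{-1}\Lambda'$, where $\Lambda'=\varpi_u(\gamma-1)\Lambda_\Gamma$ is a subgroup of $\varpi_u\Lambda$ of rank $t$. Similarly, $\delta'\Lambda_\Gamma\subseteq\varpi_u\Lambda_Y+e_x^{-1}q(0,\Lambda')$, with $q(0,\Lambda')\subseteq\varpi_u\Lambda_Y$. By \eqref{index}, the index in Lemma \ref{pairing} is in both cases at most $16^{2\nu}e_x^t\le(16e_x)^{c_x}$. This is within the required bound. So we get pairs of local quotients with $\mu\mu'\ge1/6=\kappa^2de/M$.

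For $\delta$, either the quotient of $R$ at $x_j$ has slope at least $\kappa d\cdot M^{-1}$, or the quotient of $\widehat A$ at $x$ has slope at least $\kappa e$. For $\delta'$, either the quotient of $\widehat Y$ at $x_j$ has slope at least $\kappa d\cdot M$, or the quotient of $(A,\Gamma)$ at $x$ has slope at least $\kappa e\cdot M^{-2}$.

For the first alternatives, apply Theorem \ref{global} on each component of $B_2$. Their total is $\ll dH/(\kappa d)$. For the second alternatives, keep the largest term at each $x$ and apply Theorem \ref{global} on $B$. There are fewer than $e$ terms at each $x$, so their total is $\ll eH/(\kappa e)$.
\end{proof}

\subsection{An Arakelov Inequality}

\begin{proof}[Proof of Proposition \ref{core}]
Fix $x$, and let $\cF(s)\subset V_\C$ be the kernel of the evaluation $\lambda\mapsto\lambda(s)$. Put $V(0)=V(e_x)=V^\gamma$. For $0<j<e_x$, let $V_R\subseteq V\oplus V$ be the rational period space of $R$ at $x_j$, and put
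\[
V(j)=\{v\in V^\gamma:\ (v,v)\in V_R,\ (v,-v)\in V_R^\perp\}.
\]

We bound its codimension in $V$. The space $V^\gamma$ is orthogonal to $V'$ and to $NV$. So the last condition says that $v\perp\delta(V_R)$, which imposes at most $2r$ conditions. In case (a), the condition $(v,v)\in V_R$ says that $\delta'v=0$. In case (b), the pairs $(v,v)\in V_R$ with $v\in V^\gamma$ form the kernel of $\delta$ on $V_R^\gamma$. By \eqref{dimR}, this kernel has dimension at least $2g-2c_x-2r$. In both cases
\[
\codim V(j)\le2c_x+2r(x,j)+2r'(x,j).
\]

Choose $j$ with $0\le j<e_x$ so that $V_x=V(j)\cap V(j+1)$ has the least codimension $b_x$. Put $S=\sum_xe_xb_x$. Then $S\ge\sum c_x$. Averaging over $j$ gives
\[
e_xb_x\le4e_xc_x+4\sum_{0<j<e_x}\big(r(x,j)+r'(x,j)\big).
\]
By Lemma \ref{ranks} and \eqref{small}, $S\ll H/\kappa$. We now fix $\kappa$ so that $S\le H$.

It remains to prove that $2h(A)\le S$. The orthogonal projector onto $V_R$ preserves $\cF(s)\oplus\cF(s+j/e_x)$. For $v\in V(j)_\C$, it sends both $(2v,0)$ and $(0,2v)$ to $(v,v)$. Hence $v\in\cF(s)$ if and only if $v\in\cF(s+j/e_x)$. This equivalence is also clear for $j=0$ and $j=e_x$. It follows that $\cF(s)\cap V_{x,\C}$ is invariant under $s\mapsto s+1/e_x$.

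The polarization identifies the Hodge bundle at $x$ with $\cF=\ker\phi\cap(V\otimes\cO)$. The Gauss--Manin connection on $V\otimes\cO$ is $\nabla=\mathrm d-N\,\mathrm ds$. Let $\partial$ be a nonzero regular vector field on $\PP^1$. The Kodaira--Spencer map $\KS(\partial)=\phi\circ\nabla_\partial$ sends $\cF$ into $u^{-e_x}\cL$.

The submodule $\cF'=\cF\cap(V_x\otimes\cO)$ is a direct summand of $\cF$ of corank at most $b_x$. By the invariance just proved, it has a basis in $V_x\otimes\C\{u^{e_x}\}$. Since $NV_x=0$, we get $\KS(\partial)\cF'\subseteq\cL$. Therefore every minor of $\KS(\partial)$ has order at least $-e_xb_x$ at $x$.

Finally, view $\KS(\partial)$ as a rational symmetric form on $E$, with kernel $E_0$. Its discriminant on $E/E_0$ is a nonzero rational section of $\det(E/E_0)^{-2}$, and locally it is such a minor. Hence $2\deg(E/E_0)\le S$. As $\deg E_0\le0$, we obtain $2h(A)\le S$.
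\end{proof}

\section{Proofs of the Main Theorems}\label{sec:end}

We return to an arbitrary field $k$ of characteristic $0$.

\begin{theorem}\label{precise}
Suppose that $B_{\overline k}$ has a map to $\PP^1$ of degree $d$ with ramification indices at most $e\le d$. Put $\Omega=2M=12\kappa^2de$. Let $A/K$ have dimension $g\ge1$ and trivial trace.
\begin{enumerate}
\item[(i)] We have $|A(K)_\tors|\le\Omega^{2g}$.
\item[(ii)] There is an abelian subvariety $Z\subsetneq A$ over $K$ such that the set
\[
\Sigma=\{P\in A(K):\h_L(P)\le h(A,L)/(2g^2\Omega^2)\}
\]
has at most $\Omega^{2g}$ images in $(A/Z)(K)/\tors$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the Lang--N\'eron theorem, the torsion subgroup and $\Sigma$ are finite, and the points of height $0$ are torsion. All our data are thus defined over a finitely generated field of constants, which we embed in $\C$. Extension of the constant field preserves heights, geometric abelian subvarieties and the vanishing of the trace \cite{Con06}. So we may assume $k=\C$ when proving (i), and when proving that $\Sigma$ does not satisfy (b).

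(i) The bound is multiplicative in exact sequences, so we may assume that $A$ is simple over $K$. Suppose that $T=A(K)_\tors$ is larger than $\Omega^{2g}$, and choose $l$ by Lemma \ref{normalize}. Then (a) holds for $T$, with $\eta=0$. Proposition \ref{core} gives $2h(A)\le h(A)$, so $A$ is isotrivial.

Since the trace is trivial, the monodromy is nontrivial. It provides an automorphism $\alpha\ne1$ of $(A_{\overline K},l)$ fixing $T$ pointwise. Let $Z\neq0$ be the image of $\alpha-1$, and put $Q=A/\ker(\alpha-1)^0$. Then $\alpha-1$ induces an isogeny $Q/T_Q\to Z$ of norm at most $2$. As $(A,T)$ is $M^{-2}$-bounded,
\[
1\le\chi(Z)\le4^{\dim Q}\chi(Q)/|T_Q|\le(4/M^2)^{\dim Q}<1 .
\]
This is a contradiction.

(ii) Suppose that $\Sigma$ satisfies (b). With $l$ as in Lemma \ref{normalize}, we have $\eta\le\frac14\max\{h(A),1\}$. Proposition \ref{core} gives $h(A)\le\eta$ and $S\le2\eta$. Hence $\eta\le\frac14$ and $S=0$. So $h(A)=0$, and $A$ has good reduction everywhere. Then $\h_L$ takes integer values on $A(K)$, and $\Sigma$ consists of torsion points. By (i), this contradicts (b).

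So, over the original field, $\Sigma$ has at most $\Omega^{2g}$ classes modulo some abelian subvariety $Z_1\subsetneq A_{\overline K}$. Let $G$ be the intersection of the Galois conjugates of $Z_1$, and put $Z=G^0$. Two rational points congruent modulo $Z_1$ differ by a point of $G$, and that point is torsion in $A/Z$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main}, \ref{LS} and \ref{torsion}]
Take $e=d$ and $C=7\kappa$, so that $4\Omega\le(Cd)^2$. Theorem \ref{torsion} follows from Theorem \ref{precise}(i). By part (ii), together with part (i) for $A/Z$, the set $\Sigma$ meets at most $\Omega^{4g}$ translates of $Z$. This proves Theorem \ref{main}.

Now let $P_1,\dots,P_r\in A(K)$ be linearly independent in $A/Z$, and put $m=\lfloor\Omega^{2g/r}\rfloor$. The sums $\sum n_iP_i$ with $0\le n_i\le m$ give $(m+1)^r>\Omega^{2g}$ distinct classes in $(A/Z)(K)/\tors$. So one of them lies outside $\Sigma$, and
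\[
\max_i\h_L(P_i)>\frac{h(A,L)}{2g^2r^2\,\Omega^{2+4g/r}} .
\]
The cases $r=1$ and $r=g$ give Theorem \ref{LS}.
\end{proof}

Finally, a general pencil in a very ample linear system of degree $2b+1$ has ramification indices at most $2$. For it, Theorem \ref{precise} applies with $\Omega\ll b+1$. After enlarging $C$, we may therefore replace $d^2$ by $b+1$ in all three theorems.

\end{document}
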